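# Smale's 17th problem over the reals: real zeros in average polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that takes $n$ real homogeneous polynomials of arbitrary degrees in $n+1$ variables and either finds an approximate real zero or correctly reports that there is no real zero. Its average running time under the Kostlan–Shub–Smale distribution is polynomial in the input size. The result is new already for quadratic equations.

## 1. Introduction

A *Kostlan system* $f=(f_1,\dots,f_n)$ consists of independent centered Gaussian forms on $\mathbb R^{n+1}$ with $\mathbb E f_i(x)f_i(y)=\langle x,y\rangle^{d_i}$. Put $D=\max d_i$, and let $N=\sum_i\binom{n+d_i}{n}$ be the input size. Zeros are taken on the unit sphere. An *approximate zero* is a unit vector from which projective Newton iteration converges to a real zero, with error after $j$ steps at most $2^{1-2^j}$ times the initial error.

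Smale's 17th problem [Sm] asks whether an approximate zero can be found in average polynomial time. Over $\mathbb C$ it was solved by Beltrán and Pardo [BP] with a randomized algorithm and, after Bürgisser and Cucker [BC], deterministically by Lairez [La]. Smale also posed the real problem. The best previous results over $\mathbb R$ are as follows; see also [Su26, §5.1].

* Feasibility can be decided in time $(nD)^{O(n)}$ (Renegar [Re]), and in polynomial time for a fixed number of quadrics (Barvinok [Ba93]).
* Barvinok [Ba20] gave a quasi-polynomial test separating certain quadratic systems with many near-solutions from badly unsolvable ones. It does not construct a solution. Barvinok and Rudelson [BR] certify solvability of $c\sqrt n$ random quadrics in $n$ variables.
* Subag [Su23] proved that a Kostlan system has a real zero with probability $1-O(n^{-1/2})$.
* Montanari and Subag [MS24] find a zero in polynomial time, with high probability, when there are only $n-C\sqrt{n\log n}$ equations. For square systems with $n\to\infty$ they need $D\gtrsim n^2$, where a grid search takes polynomial time.

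We use the real-number model with square roots and standard Gaussian samples.

**Theorem 1.** *There is a uniform randomized algorithm that, given $f$, returns an approximate real zero or reports that $f$ has no real zero. Its answer is always correct. For every $n$ and all degrees $d_1,\dots,d_n$, its expected running time on a Kostlan system is $N^{O(1)}$.*

**Theorem 2.** *If $n$ is large and $2\le d_i\le n^2$, a Kostlan system has no real zero with probability at most $\exp(-cn\log^2n)$.*

We do not derandomize the algorithm, and we do not optimize the constants, which are very large.

**Method.** Section 3 gives a regularized Newton method with mutually orthogonal steps. Each step exposes fresh randomness in the Jacobian, which moves the residual out of the nearly singular directions. Each step also uses up two variables, so this method solves all but polylogarithmically many equations. Section 4 solves the remaining equations by sampling, which gives a quasi-polynomial algorithm (Section 5). Section 6 shows that almost all the used variables can be reused as linear variables, which gives polynomial time. The failure probabilities are small enough to pay for an exact fallback (Section 7).

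Orthogonal increments come from [Su21, MS23], and the regularized step is that of Levenberg and Marquardt. Our use of (2) below follows [SST]. Conditioning on the trajectory in Section 6 is in the spirit of [Bo].

## 2. Preliminaries

Linear equations are removed by restricting to their kernel, so assume $d_i\ge2$. Until Section 7, $n$ is large. The letters $c,C$ denote absolute constants, and we ignore rounding. We write $\pi_V$ for orthogonal projection onto $V$ and $\nabla f$ for the Jacobian. The Weyl norm $\|f\|$ is the norm in which $f$ is a standard Gaussian vector; it is submultiplicative on forms.

By the $\alpha$-theory of Shub and Smale [SS, BCSS], a unit vector $x$ is an approximate zero if
$$\|f(x)\|\le\big[2D(1+\|f\|)(1+\|(\nabla f(x)|_{x^\perp})^{-1}\|_F)\big]^{-C}.\tag{1}$$
We output only points that pass this test.

We use Gaussian concentration and four standard facts.

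* **(G1)** If $g$ is standard Gaussian, $0\preceq Q\preceq I$ and $\operatorname{tr}Q\le k$, then $|g^TQg-\operatorname{tr}Q|\le k/10$ with probability at least $1-2e^{-ck}$. By Anderson's inequality, the lower bound persists if $g$ is shifted by a fixed vector.
* **(G2)** (Chevet.) Apply a fixed matrix $A_j$ to each index of a standard Gaussian tensor of order 2 or 3. With probability at least $1-e^{-t}$, the resulting multilinear form has norm at most $C\prod_j\|A_j\|\,(\sqrt t+\sum_j\|A_j\|_F/\|A_j\|)$.
* **(G3)** A $p\times r$ matrix, $p\ge r$, with independent Gaussian entries of variance at least $\sigma^2$ and arbitrary means satisfies $\mathbb P(\sigma_{\min}\le t)\le r(t\sqrt r/\sigma)^{p-r+1}$.
* **(G4)** With probability at least $1-e^{-t}$, we have $\|\nabla^jf\|\le CD^{2j}\sqrt{n\log D+t}$ on the ball of radius $1+1/D$, for $0\le j\le3$. This follows from a net and the Markov–Kellogg inequality.

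For a matrix $J$ and $\lambda>0$ put
$$R_\lambda(J)=(JJ^T+\lambda^2)^{-1},\qquad Q_\lambda(J)=\lambda^2(J^TJ+\lambda^2)^{-1},\qquad\tau_\lambda(J)=\operatorname{tr}Q_\lambda(J).$$
The difference $\tau_\lambda(J)-\tau_\lambda(J^T)$ is the number of columns minus the number of rows. Deleting a row or column, in any orthonormal basis, changes $\tau_\lambda$ and $\|Q_\lambda\|_F^2$ by at most 1. Deleting a row does not decrease $\tau_\lambda(J)$. For a unit vector $r$, the Schur complement formula gives
$$r^TR_\lambda(J)r=\big(\lambda^2+a^TQ_\lambda(\pi_{r^\perp}J)a\big)^{-1},\qquad a=J^Tr.\tag{2}$$
Also, for $0<\delta<1$,
$$\tau_{\delta\lambda}-2\delta^2\tau_\lambda\le\#\{\text{eigenvalues of }J^TJ\text{ at most }\lambda^2\}\le\min(2\tau_\lambda,\,4\|Q_\lambda\|_F^2).\tag{3}$$

**Lemma 3.** *Let $J$ be $p\times p'$, with $m/4\le p'-p\le2m$ and independent rows $N(0,\sigma_i^2I)$. Let $\kappa=\kappa(\lambda)$ solve*
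$$\kappa=m+\sum_i\frac{\lambda^2}{\lambda^2+\sigma_i^2\kappa}.\tag{4}$$
*Then $\kappa(\lambda)/\lambda$ is nonincreasing. For each $\lambda$, with probability at least $1-Cpe^{-cm}$, we have $\tau_\lambda(J)\asymp\kappa(\lambda)$ and $\tau_\lambda(J^T)\le C\lambda^2\sum_i\sigma_i^{-2}$.*

*Proof.* The right side of (4) decreases in $\kappa$. At $(\delta\lambda,\delta\kappa)$ it is at least $\delta\kappa$, which gives the first claim. Since $\tau_\lambda(J)\ge m/4$, applying (2) and (G1) to each row gives $\tau_\lambda(J^T)\asymp\sum_i\lambda^2/(\lambda^2+\sigma_i^2\tau_\lambda(J))$. The other claims follow. ∎

## 3. The descent

Let $F$ be an affine map plus independent centered Gaussian forms with covariances $\chi_i(\langle x,y\rangle)$, where $\chi_i(a)=c_ia^{d_i}$. Suppose we know $F$ and $\nabla F$ at all points of a subspace $W$. The terms of degree at least 2 in the variables of $W^\perp$ then retain their original law. By induction, this remains true if $W$ is enlarged adaptively.

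Take $x\in W$ with $\|x\|^2=q$, a step $w\perp W$ with $\|w\|=s$, and a subspace $W'\supset W+\mathbb Rw$. Computing covariances gives
$$F(x+w)=F(x)+\nabla F(x)w+\Omega e,\qquad\nabla F(x+w)=\nabla F(x)+s\Omega G\ \text{ on }W'^\perp.\tag{5}$$
Here $\Omega$ is diagonal, with $\Omega_{ii}^2=(\chi_i'(q+s^2)-\chi_i'(q))/s^2$. The entries of $e$ and $G$ are centered Gaussians, independent of each other and of the past. Those of $G$ have variance 1, and binomial expansion gives
$$\operatorname{Var}e_i=\frac{\chi_i(q+s^2)-\chi_i(q)-s^2\chi_i'(q)}{\Omega_{ii}^2}\in[s^4/D,\ s^4/2].$$
Since $\chi_i'$ is convex, $\Omega$ is nondecreasing along successive steps.

A *schedule* consists of $\beta$, $\rho_0$, $T$ and numbers $k_t$ with $(1-\beta)k_t\le k_{t+1}\le k_t$. Set
$$\rho_t=\rho_0(1-\beta)^t,\qquad s_t^2=\beta\rho_t,\qquad\lambda_t^2=k_t\rho_t/L,\qquad\lambda_t'^2=c_0\beta\lambda_t^2/10.$$
Call $J$ *regular at time $t$* if:

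* $\tau_{\lambda_t}(J)\le C_0Lk_t$ and $\tau_{\lambda_t}(J^T)\le1.01\,\tau_{\lambda_t}(J)$;
* for $\lambda\in\{\lambda_t,\lambda_t'\}$, we have $\tau_\lambda(J)\ge c_0k_t\lambda/\lambda_t$ and $\|Q_\lambda(J)\|_F^2\ge c_0\tau_\lambda(J)$.

The absolute constants $c_0,C_0$ come from the spectral estimates below and do not depend on $L$. We take $L=100/c_0$ and $\beta\le\beta_0:=1/(200C_0L^2)$.

A **run** starts at a point $x_0\in W_0$. Let $\Omega_t$ be the matrix in (5) for the step leading to $x_t$, with $\Omega_0=\Omega_1$. Put $b_t=\Omega_t^{-1}F(x_t)$ and $J_t=\Omega_t^{-1}\nabla F(x_t)|_{W_t^\perp}$. At time $t$ do the following.

1. Compute $y_t=R_{\lambda_t}(J_t)b_t$, $v_t=-J_t^Ty_t$ and $\Phi_t=b_t^Ty_t=\|v_t\|^2+\lambda_t^2\|y_t\|^2$. Abort unless $\Phi_t\le s_t^2$ and $\sum_{j<t}\|v_j\|^2\le3C_0L^2\beta\rho_0$. If $t=T$, stop.
2. Let $J_t'$ be the restriction of $J_t$ to $W_t^\perp\cap v_t^\perp$. Put $p_t'=Q_{\lambda_t'}(J_t')\gamma_t$, with $\gamma_t$ standard Gaussian. Abort unless $\|p_t'\|^2\ge c\sqrt\beta\,k_t$ and $\|J_tp_t'\|^2\le\beta\lambda_t^2\|p_t'\|^2$.
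3. Let $p_t$ be the nonnegative multiple of $p_t'$ with $\|v_t+p_t\|=s_t$. Set $x_{t+1}=x_t+v_t+p_t$ and $W_{t+1}=W_t+\operatorname{span}(v_t,p_t')$.

**Lemma 4.** *Suppose $\Phi_0\le s_0^2$. The probability that the run aborts by time $t$, although every Jacobian it met was regular, is at most $C\sum_{j\le t}e^{-c\beta k_j}$. For $e$, only the bound $\operatorname{Var}e_i\le0.51s^4$ is needed.*

*Proof.* Let $Q=Q_{\lambda_t'}(J_t')$. Since $\|J_t'Q\gamma\|^2\le\lambda_t'^2\gamma^TQ\gamma$, step 2 passes by (G1) and regularity.

Suppose $\Phi_t\le s_t^2$. Write $s=s_t$, $\lambda=\lambda_{t+1}$ and $R=R_\lambda(J_{t+1})$. By regularity,
$$\eta:=s^2\tau_\lambda(J_{t+1})/\lambda^2\in[100\beta,\,2C_0L^2\beta],\qquad\text{so }\eta\le1/100.$$
By (5), $b_{t+1}=r_t+e_t$, where $r_t=\Omega_{t+1}^{-1}\Omega_t(\lambda_t^2y_t+J_tp_t)$. Since $y_t^TJ_tp_t=-v_t^Tp_t=0$,
$$\|r_t\|^2\le\lambda_t^2(\Phi_t-\|v_t\|^2+\beta s^2).$$
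The row of $J_{t+1}$ in direction $r_t$ has fresh variance $s^2$ and is independent of the other rows. Hence (2) and (G1) give
$$r_t^TRr_t\le\frac{\|r_t\|^2}{\lambda^2(1+0.9\eta)}.$$
The vector $e_t$ is independent of $R$, so (G1) gives $e_t^TRe_t\le0.6\eta s^2$. The cross term $2e_t^TRr_t$ has variance at most $Cs^6/\lambda^2$. It therefore exceeds $\beta s^2$ with probability at most $\exp(-c\beta^2\lambda^2/s^2)\le e^{-c\beta k_{t+1}}$. Altogether,
$$\Phi_{t+1}\le\frac{\Phi_t-\|v_t\|^2+\beta s^2}{(1-\beta)^2(1+0.9\eta)}+0.6\eta s^2+\beta s^2.$$
The right side is at most $(1-0.19\eta)s^2\le s_{t+1}^2$. It is also at most $\Phi_t-\|v_t\|^2+\eta s^2$, and summing this inequality gives the bound on $\sum\|v_j\|^2$. ∎

**Lemma 5.** *Fix $F$. Consider a sequence of steps for which $\sum s_t^2/(\sqrt\beta k_t)\le\sigma^2$ always holds. For a fixed subspace $V$ and $a\ge\max(1,\dim V)$, we have $\|\pi_V\sum p_t\|^2\le C\sigma^2a$ with probability at least $1-e^{-2a}$.*

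*Proof.* Put $p_t=0$ on abort. The tests in step 2 are even in $\gamma_t$, so $p_t$ is conditionally symmetric. For a unit vector $w$,
$$|\langle p_t,w\rangle|\le Cs_t(\sqrt\beta k_t)^{-1/2}|\langle Q\gamma_t,w\rangle|.$$
Thus $\sum\langle p_t,w\rangle$ is $C\sigma$-subgaussian. Take a union bound over a $1/2$-net of the unit sphere of $V$. ∎

**The standard schedule.** For a homogeneous system we start at $x_0=0$, where $b_0$ and $J_0$ vanish, and take
$$\rho_0=1,\qquad k_t=m+L^{-1}\sum_i\min(1,d_i\rho_t).\tag{6}$$
Then $q_t:=\|x_t\|^2=1-\rho_t$. Extend each matrix $G$ in (5) to the whole space by independent Gaussian columns. This exhibits $J_t$ as a *completed matrix* $\tilde J_t$ with $\dim W_t$ columns deleted. For $t\ge1$, the entries of $\tilde J_t$ are independent centered Gaussians, and those in row $i$ have variance
$$\sigma_i^2=\frac{s_{t-1}^2}{1-(q_{t-1}/q_t)^{d_i-1}}\asymp\beta\rho_t+q_t/d_i,\qquad\sigma_i^2\le1.$$
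At $(\lambda,\kappa)=(\lambda_t,k_t)$, the $i$-th term of (4) is $\asymp(1+Lq_t/(d_i\rho_t))^{-1}$. This lies between $c\min(1,d_i\rho_t)/L$ and $C\min(1,d_i\rho_t)$. Hence $ck_t\le\kappa(\lambda_t)\le CLk_t$.

Suppose $\tilde J_t$ has the shape required in Lemma 3 and $\dim W_t=o(m)$. Then Lemma 3, together with (3) for a small constant $\delta$, shows that $J_t$ is regular with probability at least $1-Cne^{-cm}$.

## 4. Solving the remaining equations

Let $P\to\infty$ be a parameter, and set
$$S=\log^2P,\quad\epsilon=e^{-S},\quad\beta=S^{-12},\quad m\ge S^{50},\quad\mathcal L=Sm,\quad\mathcal E=S^{22}m\le P/10.\tag{7}$$
Note that $P^C=\epsilon^{-o(1)}$.

We will hide $m$ equations and $m/2$ variables from the descent. A *seed* $\omega$ is the descent's internal randomness. The next proposition says that enough seeds solve the hidden equations too.

Fix a probability measure $\mu$ on seeds and points $u_\omega$ of a Euclidean space $X$. Write $\hat u=u/\|u\|$. Let $\xi=(\xi_1,\dots,\xi_m)$ and the entries of a matrix $\Xi$ be independent centered Gaussian fields on $X$, in one of two settings.

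* **(I)** Here $\|u_\omega\|=1$ and $T_\omega=X\cap u_\omega^\perp$. The covariances are $\langle x,y\rangle^d$ for $\xi$ and $d\langle x,y\rangle^{d-1}$ for $\Xi$, where $d\in[2,P]$ depends on the row.
* **(II)** Here $1/\beta\le\|u_\omega\|\le P$ and $T_\omega=X\oplus X_0$ for a fixed space $X_0$. The covariances are $q\langle x,y\rangle+\frac12\langle x,y\rangle^2$ for $\xi$ and $q+\langle x,y\rangle$ for $\Xi$, where $q\in[\frac12,1]$.

Given deterministic $\mathsf a_\omega,\mathsf A_\omega,\bar{\mathsf B}_\omega,\bar{\mathsf C}$, put
$$\mathsf B_\omega=\bar{\mathsf B}_\omega+\nabla\xi(u_\omega)\pi_X,\qquad\mathsf T_\omega=\binom{\mathsf A_\omega}{\mathsf B_\omega},\qquad\mathsf C_\omega=\bar{\mathsf C}+\Xi(u_\omega),\qquad\mathsf J_\omega=(\mathsf T_\omega\mid\mathsf C_\omega).$$
Here $\mathsf T_\omega$ acts on $T_\omega$, the matrix $\mathsf C_\omega$ has $m/2$ columns, and $\mathsf J_\omega$ is square. Assume:

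* **(H1)** $\mu(\|\pi_V\hat u_\omega\|^2>C\beta)\le e^{-10\mathcal L}$ whenever $\dim V\le10\mathcal L$.
* **(H2)** $\mu(\operatorname{dist}(\hat u_\omega,V)\le\epsilon^{1/40})\le e^{-2\mathcal L}$ whenever $\dim V\le M':=20\mathcal E/S$.
* **(H3)** $\|\mathsf a_\omega\|^2\le\operatorname{Var}\xi_1(u_\omega)$, and $\|\bar{\mathsf B}_\omega\|,\|\bar{\mathsf C}\|,\tau_1(\mathsf A_\omega)\le P$.
* **(H4)** The spectral subspace $N_\omega$ of $\mathsf A_\omega^T\mathsf A_\omega$ for $[0,P^{-2}]$ has dimension at most $0.6m$, and $\|\pi_Xv\|\ge\|v\|/P$ on it.

**Proposition 6.** *With probability at least $1-CSe^{-\mathcal E}$, the seeds satisfying*
$$\|\mathsf a_\omega+\xi(u_\omega)\|\le\epsilon^{0.9},\qquad\|\mathsf J_\omega^{-1}\|\le\epsilon^{-0.3}\tag{8}$$
*have $\mu$-measure at least $e^{-1.5\mathcal L}$.*

*Proof.* **Step 1: small values.** Divide $\mathsf a_\omega+\xi(u_\omega)$ by the standard deviation of $\xi_1(u_\omega)$. The result has the form $\zeta_\omega=a_\omega+(\langle g_i,\phi_{i\omega}\rangle)_{i\le m}$, with $\|a_\omega\|\le1$, standard Gaussian vectors $g_i$, and unit vectors $\phi_{i\omega}$. We claim that for every unit vector $\psi$,
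$$\mu(|\langle\psi,\phi_{i\omega}\rangle|>C\beta)\le e^{-10\mathcal L}.\tag{9}$$
In setting (I), $\psi$ is a symmetric tensor. Flatten it along its first index, and let $V$ be spanned by the top $\beta^{-2}$ singular vectors. Replacing one argument of $\psi(\hat u,\dots,\hat u)$ by $\pi_V\hat u$ changes its value by at most $\beta$. Doing this twice bounds the value by $2\beta+\|\pi_V\hat u\|^2$, and (H1) applies. In setting (II), the linear part adds at most $C/\|u\|\le C\beta$. This proves (9).

Choose $1+\epsilon^2=t_0>\dots>t_K=\epsilon^2$ with $t_{j-1}\le2t_j$ and $K\le4S$. Write $g=(g_i)$ as a sum of independent Gaussian increments with variances $t_{j-1}-t_j$. Let $\zeta^j_\omega$ be defined using the first $j$ increments, and put
$$w_j(\omega)=(\epsilon^2/t_j)^{m/2}e^{-\|\zeta_\omega^j\|^2/2t_j},\qquad Z_j=\int w_j\,d\mu+e^{-3\mathcal L},\qquad Y_j=\sqrt{\log(e^2/Z_j)}.$$
Then $Z_j$ is a martingale, and $Y_0^2\le\mathcal L+m$.

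Differentiate $Z_j$ with respect to the standardized $j$-th increment, in a unit direction. We have $\|\zeta^j_\omega\|^2/t_j\le2\log(1/w_j)$. By (9), applied to each row, and the concavity of $w\sqrt{\log(e^2/w)}$, the derivative is at most
$$C\beta Z_jY_j+Cme^{-10\mathcal L}\le C'\beta Z_jY_j.$$
Thus $Y_j$ is $C\beta$-Lipschitz in this increment.

Condition on the earlier increments. The martingale property gives $\mathbb P(Y_j\le Y_{j-1}+1)\ge\frac12e^{-Y_{j-1}^2}$. Also $Y_{j-1}^2\le3\mathcal L+2$. Gaussian concentration therefore gives $Y_j\le Y_{j-1}+1+C\beta\sqrt{\mathcal E}$ with probability at least $1-e^{-\mathcal E}$.

Summing over $j$ and using (7) gives $Y_K\le(1+o(1))\sqrt{\mathcal L}$. Call a seed *close* if $\|\zeta_\omega\|\le P\epsilon$. The other seeds contribute at most $e^{-3\mathcal L}$ to $Z_K$. So close seeds have measure at least $e^{-1.01\mathcal L}$.

**Step 2: few close seeds are degenerate.** Call a seed *degenerate* if it is close and $\sigma_{\min}(\mathsf B_\omega|_{N_\omega})\le\epsilon^{0.1}$. Put $M=100\mathcal E/\mathcal L$. For an $M$-tuple of seeds write $u_i=u_{\omega_i}$ and $V_i=\pi_XN_{\omega_i}$. Call the tuple *separated* if, for all $i\ne j$, the vector $\hat u_j$ has distance at least $1/2$ from $V_i+\operatorname{span}(u_l:l\ne j)$. By (H1), if a set of seeds has measure at least $e^{-2\mathcal L}$, then at least half of its $M$-tuples are separated.

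Fix a separated tuple. For $i\neq j$ there is a linear form $\varphi_{ij}$ of norm at most 2 that equals 1 at $u_j$ and vanishes on $V_i$ and at the other $u_l$. Fix $i$, and let $\varphi=\varphi_{ji}$ for any $j\ne i$. For $v\in V_i$ consider the polynomials
$$\varphi(x)^2,\qquad\varphi(x)\Big(\langle v,x-u_i\rangle-\sum_{j\ne i}\langle v,u_j-u_i\rangle\varphi_{ij}(x)\Big).$$
In setting (I) they are homogeneous, and we multiply them by $\langle u_i,x\rangle^{d-2}$.

These polynomials vanish to second order at every $u_j$ with $j\ne i$. Their linear combinations realize any value at $u_i$ and any derivative along $V_i$, with Cameron–Martin norm at most $P^C$ times the size of these data. By (H4), the Gaussian vector $(\zeta_{\omega_i},\mathsf B_{\omega_i}|_{N_{\omega_i}})_{i\le M}$ therefore has covariance at least $P^{-C}I$.

Write it as an independent vector plus $N(0,P^{-C}I)$ and apply (G3). All $M$ seeds are degenerate with probability at most
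$$\big[(P^C\epsilon)^m(P^C\epsilon^{0.1})^{0.4m}\big]^M\le e^{-1.03M\mathcal L}.$$
Apply Markov's inequality to the measure of separated tuples of degenerate seeds. It shows that degenerate seeds have measure above $e^{-1.02\mathcal L}$ with probability at most $2e^{-\mathcal E}$.

**Step 3: the matrix $\mathsf T$.** By (H3), Gaussian concentration and Markov's inequality, with probability at least $1-e^{-P}$ all seeds outside a set of measure $e^{-P}$ satisfy
$$\|\mathsf BQ_1(\mathsf A)^{1/2}\|\le P^4,\qquad\|R_1(\mathsf T)^{1/2}\mathsf C\|\le P^4.\tag{10}$$
Let $\mathcal G$ be the set of close, nondegenerate seeds satisfying the first inequality. It depends only on $\xi$ and has measure at least $e^{-1.1\mathcal L}$.

For a seed in $\mathcal G$, write $v=v'+v''$ with $v'\in N_\omega$ and $v''\perp N_\omega$. Then $\|v''\|\le P\|\mathsf Av\|$ and $\epsilon^{0.1}\|v'\|\le\|\mathsf Bv\|+2P^5\|\mathsf Av\|$. Hence $\sigma_{\min}(\mathsf T)\ge\epsilon^{0.1}P^{-6}$.

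**Step 4: the last columns.** Let $U_\omega$ be the cokernel of $\mathsf T_\omega$. Call $\omega\in\mathcal G$ *singular* if $\sigma_{\min}(\pi_{U_\omega}\mathsf C_\omega)\le\epsilon^{0.1}$.

Draw $M'$ seeds from $\mu(\cdot\mid\mathcal G)$. By (H2), with probability at least $1/2$ each $\hat u_i$ has distance at least $\epsilon^{1/40}$ from the span of its predecessors. In that case, given the earlier $\Xi(u_j)$, the entries of $\Xi(u_i)$ are independent with standard deviation at least $\epsilon^{1/40}$. By (G3), all $M'$ seeds are singular with probability at most $\epsilon^{M'/20}=e^{-\mathcal E}$.

If the nonsingular fraction of $\mathcal G$ is below $1/(4M')$, then all $M'$ seeds are singular with probability at least $3/4$ over the draw. So this event has probability at most $4e^{-\mathcal E}$.

Finally, take a nonsingular seed satisfying (10). To solve $\mathsf Tv+\mathsf Cw=r$, first project onto $U_\omega$ to find $w$, and then apply the pseudoinverse of $\mathsf T$. This gives $\|\mathsf J^{-1}\|\le P^C\epsilon^{-0.2}$. ∎

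## 5. From quasi-polynomial to subexponential time

**Proposition 7.** *Let $D\le n^2$, $P=n^{10}$ and $S^{50}\le m\le nS^{-21}/200$, with the notation (7). There is an algorithm of cost $N^Ce^{2\mathcal L}$ that finds a point passing (1) with probability at least $1-e^{-\mathcal E/2}$.*

*Proof.* Let $X$ be a coordinate subspace of codimension $m/2$. Let $F$ consist of the first $n-m$ equations, restricted to $X$. Use the schedule (6), stopping when $\rho_T\le\epsilon^2$. Then $T\le3S^{13}$.

For one seed, make up to $S^{35}$ runs. Each starts at 0 and keeps the subspace $W$ built by the earlier runs. Thus $\dim W=O(S^{48})=o(m)$. A run *succeeds* if it does not abort and $\tau_{1/P}(J_T^T)\le m/50$. Let $u_\omega$ be the normalized endpoint of the first successful run.

By Lemmas 3 and 4, each run fails with conditional probability at most $e^{-c\beta m}$. So all runs fail with probability at most $e^{-2\mathcal E}$. With probability at least $1-2e^{-2\mathcal E}$ over $F$, at least half of the seeds succeed. Fix such an $F$, and let $\mu$ be the seed law conditioned on success.

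We work on the event (G4) with $t=n^2$. Then $\Phi_T\le s_T^2$ gives $\|F(u_\omega)\|\le P^C\epsilon$.

Apply Proposition 6 in setting (I). Take $\xi$ to be the last $m$ equations on $X$, $\Xi=\nabla f|_{X^\perp}$, $\mathsf A_\omega=\nabla F(u_\omega)|_{T_\omega}$, and all means zero. Then $\mathsf J_\omega=\nabla f(u_\omega)|_{u_\omega^\perp}$.

Hypothesis (H3) is immediate. The matrix $\mathsf A_\omega$ contains $J_T$ as a submatrix, with rows multiplied by factors at least 1. Hence $\dim N_\omega\le m/2+m/25$, which gives (H4).

The $v_t$ are orthogonal, so $\|\sum v_t\|^2\le C\beta$. Also $k_t\ge cn\rho_t$. Apply Lemma 5 to each run, with $\nu=cnS^{-7}$, to get
$$\mu(\|\pi_Vu\|^2>C\beta+a/\nu)\le e^{-a}\qquad\text{for }a\ge\max(\dim V,\mathcal L).\tag{11}$$
Since $10\mathcal L\le\beta\nu$, this gives (H1).

For (H2), put $\theta=\epsilon^{1/40}$ and note that $M'\le n/10$. Suppose a set of seeds of measure above $e^{-2\mathcal L}$ has all its points within $\theta$ of a subspace of dimension $n/10$. Let $x,y$ be independent points drawn from that set. Let $\tilde x$ be the projection of $x$ off the top $\nu/10$ eigenvectors of $\mathbb E xx^T$. Then $\mathbb E\langle\tilde x,\tilde y\rangle^2\le10/\nu$.

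By (11), except with probability $2e^{-8\mathcal L}$, we have $\|\tilde x\|^2\ge1/2$ and $\langle\tilde x,\tilde y\rangle^2\le C\beta$. Hence
$$\mathbb E\langle\tilde x,\tilde y\rangle^4\le C\beta/\nu=o(1/n).$$
So the set contains points $x_1,\dots,x_n$ with $\|\tilde x_i\|^2\ge1/2$ and $\sum_{i\ne j}\langle\tilde x_i,\tilde x_j\rangle^4=o(n)$. By the Schur product theorem,
$$(\langle x_i,x_j\rangle^d)_{ij}\succeq(\langle x_i,x_j\rangle^{d-2}\langle\tilde x_i,\tilde x_j\rangle^2)_{ij}.$$
The matrix on the right has diagonal entries at least $1/4$, and its off-diagonal part has squared Frobenius norm $o(n)$. So for every $d\ge2$ the matrix on the left has at least $n/2$ eigenvalues above $1/8$.

Consider all configurations with this eigenvalue property that lie within $\theta$ of some $n/10$-dimensional subspace. Discretizing a basis and the coordinates gives a $C\theta$-net of them, of size $(P^C/\theta)^{n^2/5+n}$. For a fixed member of the net, the probability that $\|F(x_i)\|\le P^C\theta$ for all $i$ is at most $(P^{C'}\theta)^{(n-m)n/2}$. By a union bound, (H2) fails with probability at most $e^{-n^2}$.

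The algorithm draws $e^{2\mathcal L}$ seeds. Except with probability $CSe^{-\mathcal E}$, one of them satisfies (8). For that seed, the product of the residual, the second derivative bound and $\|\mathsf J_\omega^{-1}\|^2$ is at most $\epsilon^{0.3-o(1)}$. By Kantorovich's theorem, Newton's method in $u_\omega+u_\omega^\perp$ converges quadratically. After $C\log N$ iterations the normalized iterate passes (1). The algorithm performs these iterations from every $u_\omega$. ∎

Taking $m=nS^{-21}/200$ proves **Theorem 2**.

## 6. Polynomial time for small degrees

In this section $D\le\log^{110}n$. For a large absolute constant $A$, set
$$h=\log^An,\qquad k_*=h^A,\qquad\Lambda=k_*^A,\qquad P=\Lambda^A.$$
We use (7) with this $P$, so now $S\asymp(\log\log n)^2$. The letter $\ell$ denotes quantities bounded by $h^C$ with $C$ independent of $A$. An event is *negligible* if it has probability at most $e^{-ch}$.

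**Proposition 8.** *For $S^{50}\le m\le\log^{110}n$, there is an algorithm of cost $N^Ce^{2\mathcal L}$ that finds a point passing (1) with probability at least $1-e^{-\mathcal E/2}$.*

### 6.1 The first stage

Put $\bar n=\sum d_i$. Using extra Gaussian samples, split $f=f^-+f^+$ into independent scaled Kostlan systems, where $f_i^+$ carries the fraction $(d_i-1)/\bar n$ of the variance.

Make one run on all equations and variables. Use the schedule (6) with $\beta_0$ in place of $\beta$ and $h$ in place of $m$. Write $n_t=\bar n\rho_t$, and stop when $n_T\le k_*$. Thus $T=O(\log n)$.

This run uses the values of $f$ but the Jacobians of $f^-$. The increments of $f^+$ along the path are independent, and they add at most $2Ds_t^2/\bar n=o(s_t^4)$ to $\operatorname{Var}e_i$. So Lemma 4 applies. Regularity follows as in Section 3 after appending $h$ auxiliary columns, because $k_t\ge ck_*\gg h$. Thus abort is negligible. By (G1) and $\operatorname{Var}e_i\ge s^4/D$, we may also assume
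$$\lambda_t\|y_t\|\ge cs_t/\sqrt D\qquad(1\le t<T).\tag{12}$$

Let $E=W_T^\perp$, $W_j^\circ=W_j\cap x_T^\perp$ and $W^\circ=W_T^\circ$. For $y=z+v\in W^\circ\oplus E$ define
$$F_i(y)=\frac{\bar n\,f_i(x_T+y/\sqrt{\bar n})}{(d_i(d_i-1)q_T^{d_i-2})^{1/2}},\qquad F(y)=b+J_Wz+J_Ev+\tfrac12H(y,y)+F_{\ge3}(y),$$
where the second formula is the Taylor expansion. Write $J_E=J^-+J^+$ for the contributions of $f^-$ and $f^+$.

Condition on the first stage and on $b$, $J_W$, $J^-$ and $H|_{W^\circ\times(W^\circ\oplus E)}$. The following objects are then independent and have their original laws:

* $J^+$, which has independent $N(0,q_T)$ entries;
* the map $v\mapsto\frac12H(v,v)$ on $E$, whose coordinates have covariance $\frac12\langle v,v'\rangle^2$;
* the terms of $F_{\ge3}$ of degree at least 2 in $E$.

Call a matrix *flat* if $\tau_\lambda\le C\lambda$ for $\lambda\ge h^2$, and $\tau_\lambda\ge c\lambda$ for $h^2\le\lambda\le P$. Both $J^-$ and $J_E$ differ in $O(h)$ columns from Gaussian matrices with row variances $\asymp\bar n/d_i$. By Lemma 3 with $h$ in place of $m$, they are flat outside a negligible event.

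### 6.2 Conditioning on the trajectory

Put $y_t'=J_tp_t'/\lambda_t'^2$ and $\mathcal D=(v_t,y_t,p_t',y_t')_{t<T}$. These data determine every $x_t$ and $W_t$. Call a subspace of $\mathbb R^n$ *graded* if it is invariant under projection onto the equations of each degree. Let $Y$ be the smallest graded subspace containing all $y_t,y_t'$. Its dimension is at most $2TD$.

Let $\mathbb G$ be the Gaussian law obtained from the law of $(f^-,f^+)$ by imposing, for $1\le t<T$, the linear constraints
$$J_t^Ty_t=-v_t,\qquad b_t+J_tv_t=\lambda_t^2y_t,\qquad J_tp_t'=\lambda_t'^2y_t',\tag{13}$$
and reweighting by $\prod_t\exp(-\frac12\|\pi_{W_{t+1}^\perp}J_t^Ty_t'\|^2)$. Its covariance is at most the original covariance.

**Lemma 9.** *Fix data $\mathcal D$ that pass the tests of the run and satisfy (12).*

*(a) Under $\mathbb G$, the parts of degree $0$, $1$ and at least $2$ in $E$ are independent. The last part has its original law, and the part of degree 1 is centered. If $Z\supset Y$ is graded, the $Z$- and $Z^\perp$-components of the degree 1 part are independent, and the second has its original law.*

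*(b) The mean of $f$ under $\mathbb G$ is $\sum_{l=1}^{T-1}\bar f_l$, where $\bar f_l$ depends only on $\pi_{W_{l+1}}x$ and $\|\bar f_l\|\le\ell\sqrt{n_l}$.*

*(c) Every event $\mathcal B$ satisfies $\mathbb P(\mathcal B\mid\mathcal D)\le e^{h/10}\,\mathbb G(\mathcal B)^{1/2}$.*

*Proof.* (a) The constraints and weights split into conditions on the degree 0 part and conditions on the vectors $\pi_EJ_t^Ty_t$ and $\pi_EJ_t^Ty_t'$. The latter are centered and involve only the $Y$-component of the degree 1 part. The original law is invariant under rotations among equations of equal degree, so (a) follows.

(b) Let $V_l=W_{l+1}\ominus W_l$. Let $e_j,G_j$ be the variables in (5) for step $j$. Define group $l$ to consist of the standardized $e_{l-1}$ and the matrices $G_j|_{V_l}$, $j<l$. These groups are independent standard Gaussian vectors, and group $l$ depends only on $f^\pm|_{W_{l+1}}$.

Since $b_l=r_{l-1}+e_{l-1}$ and $\mathcal D$ determines $r_{l-1}$, the constraints and weights factor over the groups. The mean of a group minimizes its squared norm plus the quadratic penalties, subject to the constraints. So it suffices to give one feasible point with zero penalty. Take $G_j|_{V_l}=0$ for $j<l-1$, and
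$$s_{l-1}G_{l-1}|_{V_l}=-\frac{y_lv_l^T}{\|y_l\|^2}+\frac{\lambda_l'^2y_l'p_l'^T}{\|p_l'\|^2},\qquad e_{l-1}=\lambda_l^2y_l-r_{l-1}+\frac{\|v_l\|^2}{\|y_l\|^2}y_l.$$
This point is feasible because $v_l\perp p_l'$ and $y_l\perp y_l'$. By the tests and (12), its standardized norm is at most $\ell\lambda_l/s_l\le\ell\sqrt{n_l}$.

(c) Reveal the data in the order $y_t,v_t,p_t',y_t'$. With the other variables fixed, the substitution $e_{t-1}=(J_tJ_t^T+\lambda_t^2)y_t-r_{t-1}$ has Jacobian $\det(J_tJ_t^T+\lambda_t^2)$. Given $y_t$, revealing $v_t$ is a linear conditioning. Next, given the system, $p_t'$ has density proportional to
$$\det(I+J_t'^TJ_t'/\lambda_t'^2)\exp\big(-\tfrac12\|p_t'+J_t'^TJ_t'p_t'/\lambda_t'^2\|^2\big).$$
Given $p_t'$, revealing $y_t'$ is again a linear conditioning. By Bayes' formula, $\mathbb P(\cdot\mid\mathcal D)$ has density $\Theta/\mathbb E_{\mathbb G}\Theta$ with respect to $\mathbb G$, where
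$$\Theta=\prod_t\det(I+J_tJ_t^T/\lambda_t^2)\det(I+J_t'J_t'^T/\lambda_t'^2).$$

Let $\Delta$ be one of these at most $2T$ factors. Let $\hat\Delta$ be the same determinant with the matrix replaced by $\pi_{Y^\perp}J_t|_E$. By interlacing,
$$\hat\Delta\le\Delta\le\hat\Delta\,(1+\|J_t\|^2/\lambda_t'^2)^{CTD}.$$
By (a) and Cauchy–Binet, $\hat\Delta/\mathbb E\hat\Delta$ is a convex combination of normalized Wishart determinants. Each is distributed as a product of independent variables $\chi_j^2/j$ with distinct $j\le n$. Since $\mathbb E\log(\chi_j^2/j)\ge-2/j$ and $\|\chi_j^2/j\|_p\le1+2p/j$, the inequalities of Jensen and Minkowski give
$$\mathbb E\log\hat\Delta\ge\log\mathbb E\hat\Delta-C\log n,\qquad\|\hat\Delta\|_p\le n^{Cp}\,\mathbb E\hat\Delta.$$
Moreover $\|J_t\|/\lambda_t'\le n^{CD}\|f^-\|$. By the proof of (b), $\|f^-\|$ has $L^p(\mathbb G)$-norm at most $n^{CD}\sqrt p$.

Bound $\mathbb E_{\mathbb G}\Theta$ below by Jensen's inequality, and $\mathbb E_{\mathbb G}\Theta^2$ above by Hölder's. The ratio $\mathbb E_{\mathbb G}\Theta^2/(\mathbb E_{\mathbb G}\Theta)^2$ is then at most $\exp(CT^2D^2\log n)\le e^{h/5}$. Cauchy–Schwarz finishes the proof. ∎

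### 6.3 Old directions are almost linear

Let $Z$ be the smallest graded subspace containing $Y$, $b$ and the range of $J_W$. Then $\dim Z\le h$. Let $U$ be the spectral subspace of $J_EJ_E^T$ for $[0,\Lambda^2]$. Put
$$A_*=(J_EJ_E^T+\Lambda^2)^{-1/4},\qquad B_*=(J_E^T\pi_{Z^\perp}J_E+\Lambda^2)^{-1/4}.$$
Both have operator norm at most $\Lambda^{-1/2}$. By flatness, both have Frobenius norm at most $\ell$, and $\dim U\ge c\Lambda$. Define
$$\|r\|_-=\|A_*r\|,\qquad|z|=\max_{j<T}\sqrt{n_j}\,\|\pi_{W_j^\circ}z\|,\qquad\|z+v\|_+=|z|+\sqrt\Lambda\|z\|+\|B_*^{-1}v\|.$$

**Lemma 10.** *Outside a negligible event, for all $z\in W^\circ$ and all $y,y'$,*
$$\|H(z,y)\|_-\le\ell\Lambda^{-1/2}\|z\|\,\|y\|_+,\tag{14}$$
$$\|H(y,y')\|_-\le\ell\Lambda^{-1/2}(\|y\|\,\|y'\|_++\|y\|_+\|y'\|),\tag{15}$$
$$\|\pi_UJ_Wz\|\ge\sqrt\Lambda\,|z|/\ell.\tag{16}$$

*Proof.* By Lemma 9(c), it suffices to bound by $e^{-h}$ the $\mathbb G$-probability that an estimate fails while $J_E$ is flat and $\|J_E\|\le n^C$. We treat the blocks of $H$ in turn.

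*The block $E\times E$.* It is independent of $A_*$ and $B_*$. Split $E$ into $O(\log n)$ spectral subspaces on which $B_*^{-2}\asymp2^j$. The $j$-th has dimension at most $\ell2^j$. By (G2), the norm of $A_*H$ on a pair of them is at most $\ell\Lambda^{-1/2}(2^{j/2}+2^{j'/2})$. Summing gives (15) on this block.

*The block $W^\circ\times E$.* Condition on the degree 0 part, which fixes $Z$. Let $z$ belong to an orthonormal basis of $W^\circ$. Since $z\perp x_T$, Lemma 9(a) shows that $\pi_{Z^\perp}H(z,\cdot)|_E$ is standard Gaussian and independent of $J_E$. So (G2) applies to it. The matrix $\pi_ZH(z,\cdot)|_E$ is centered, has covariance at most $I$, has at most $h$ rows, and is independent of $B_*$. Hence $\|\pi_ZH(z,\cdot)B_*\|_F\le\ell$. This gives (14) for $y\in E$.

*The block $W^\circ\times W^\circ$.* It is independent of $A_*$, so its centered part satisfies $\|\cdot\|_-\le\ell\|z\|\|z'\|$. By Lemma 9(b), its mean has Euclidean norm at most $\ell\|z\|\sum_{j\le T}\sqrt{n_j}\|\pi_{W_j}z'\|$.

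Write $\pi_{W_j}z'=\pi_{W_j^\circ}z'+\alpha_jx_j$. Then $\alpha_T=0$ and
$$q_j(\alpha_j-\alpha_{j+1})=-\langle\pi_{W_{j+1}^\circ}z',\,x_{j+1}-x_j\rangle.$$
Since $q_j\ge\beta_0$ for $j\ge1$, we get $|\alpha_j|\le CT\|z'\|_+/\sqrt{\bar n}$. So the mean has norm at most $\ell\|z\|\|z'\|_+$. This completes (14) and (15).

*Proof of (16).* Fix $j<T$. Take $g\in W_j^\circ$, and $a\in Y^\perp$ supported on the equations of one degree $d$. Consider the system
$$x\mapsto a\,\langle g,x\rangle\,\langle x_{j+1}-x_j,x\rangle\,\langle x_T,x\rangle^{d-2}.$$
It vanishes on $x_t+V_t$ for every $t$, through the second factor if $t<j$ and through the first if $t\ge j$. So adding it to $f^-$ changes no constraint and no weight, and it does not change $J_E$. Its Weyl norm is at most $s_j\|a\|\|g\|$, and its Jacobian at $x_T$ is $s_j^2q_T^{d-2}ag^T$.

Under $\mathbb G$, the component of $f^-$ in the span of these systems thus has its original law and is independent of the rest. Therefore
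$$J_W=J'+\sqrt{n_j/\ell}\;\Gamma\pi_{W_j^\circ},$$
where $\Gamma:W_j^\circ\to Y^\perp$ is standard Gaussian and independent of $J'$ and $U$. Project onto the subspace of $U$ orthogonal to $Y$ and to the range of $J'$. The projected $\Gamma$ has at least $c\Lambda$ rows and at most $2T$ columns. Its least singular value is at least $c\sqrt\Lambda$ except with probability $e^{-c\Lambda}$. ∎

Let $j_0$ be the last index with $n_{j_0}\ge\epsilon^{-4}$. Put $W_{\rm old}=W_{j_0}^\circ$ and $X_0=W^\circ\ominus W_{\rm old}$. Then
$$\dim X_0=O(S),\qquad\|\pi_{W_{\rm old}}y\|\le\epsilon^2\|y\|_+.\tag{17}$$
Write $y^\flat$ for the projection of $y$ onto $X_0\oplus E$, and put $J_*=(J_W\mid J_E)$. We claim that
$$\|y\|_+\le\ell\,(\|J_*y\|_-+\sqrt\Lambda\,\|y^\flat\|).\tag{18}$$
Let $y=z+v$ and $\hat J=\pi_{Z^\perp}J_E$. The singular value decomposition gives
$$\|B_*^{-1}v\|^2\le\|(\hat J\hat J^T+\Lambda^2)^{-1/4}\hat Jv\|^2+\Lambda\|v\|^2.$$
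Here $\hat Jv=\pi_{Z^\perp}J_*y$. The inverse of a compression of a positive matrix, extended by zero, is at most the inverse of that matrix. Since the square root is operator monotone, the first term is at most $\|J_*y\|_-^2$. Next, (16) gives $\sqrt\Lambda|z|/\ell\le C\sqrt\Lambda\|J_*y\|_-+\Lambda\|v\|$. Finally, $\sqrt\Lambda\|z\|\le\sqrt\Lambda\|y^\flat\|+|z|$. This proves (18).

### 6.4 The second stage

We first need a spectral estimate whose failure probability is useful even when $m<\log n$.

**Lemma 11.** *Let $J^0$ be a fixed flat $p\times p'$ matrix, with $p\le n$ and $m/4\le p'-p\le m$. Let $J=J^0+\sqrt q\,G$, with $G$ standard Gaussian and $h^4\le q\le k_*^3$. Fix $1\le\lambda\le k_*^3$. Outside an event of probability $CPe^{-cm}+Cne^{-ch}$, if $J$ is flat then $\tau_\lambda(J^T)\le C\lambda$ and $\tau_\lambda(J)\asymp m+\lambda$.*

*Proof.* We may assume $J^0$ is diagonal, with entries $0\le a_1\le\dots\le a_p$. Put $\tau=\tau_\lambda(J)\ge m/4$ and $\theta=\lambda^2+q\tau$.

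Let $Q$ be the matrix $Q_\lambda$ of $J$ with row $i$ deleted. Column $i$ of the remaining matrix is pure noise, so (2) and (G1) give $Q_{ii}\ge c\lambda^2/\theta$. For the deleted row $x$, (G1) gives both $x^TQx\ge cq\tau$ and $x^TQx\ge a_i^2Q_{ii}/2-Cq\tau$. This proves the first of the bounds
$$\lambda^2R_\lambda(J)_{ii}\le\frac{C\lambda^2}{\theta+a_i^2\lambda^2/\theta},\qquad Q_\lambda(J)_{ii}\ge\frac{c\lambda^2}{\theta+a_i^2\lambda^2/\theta}.\tag{19}$$
For the second, let $x$ be column $i$, and let $Q$ be the matrix $Q_\lambda$ of $J^T$ with row $i$ deleted. Then (2) and (G1) give $Q_{ii}\le C\lambda^2/\theta$ and $x^TQx\le2a_i^2Q_{ii}+Cq\tau$. Each bound fails with probability at most $Ce^{-cm}$. We use them for $i\le P$.

For $i>P$, flatness gives $a_i\ge ci$ and $\tau\le Ck_*^3$. Repeat the row argument with $\tau+h$ in place of $\tau$ in the upper bounds from (G1). Except with probability $Ce^{-ch}$, it gives $\lambda^2R_\lambda(J)_{ii}\le Ck_*^{12}/i^2$. These terms sum to at most 1.

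With $w=\theta/\lambda\ge\sqrt q\ge h^2$, the fractions in (19) are constant multiples of $\lambda w/(w^2+a_i^2)$. Flatness of $J^0$ now gives $\tau_\lambda(J^T)\le C\lambda$, and hence $\tau\le m+C\lambda$. If $\lambda\le m$ we are done. Otherwise $w\le Ck_*^3$, and summing the second bound in (19) gives $\tau\ge c\lambda$. ∎

By flatness and (3), there are subspaces $\mathcal H\subset Z^\perp$ of dimension $m$ and $X'\subset E$ of dimension $m/2$ such that
$$\|\pi_{\mathcal H}J^-\|\le h^3,\qquad\|J^-|_{X'}\|\le h^3.$$
They can be computed by diagonalizing quadratic forms by congruence. Put $X=E\ominus X'$ and $\mathcal M=(\mathcal H\oplus J_WW_{\rm old})^\perp$. For $u\in X$ define
$$F^\circ(u)=b+J_Eu+\tfrac12H(u,u),\qquad J_uy=J_*y+H(u,y^\flat).$$

Apply the descent to $\pi_{\mathcal M}F^\circ$ on $X$. Here $\Omega=I$. Use $\beta=S^{-12}$, $\rho_0=k_*^2$ and $k_t=m+\rho_t/L$, and stop when $\rho_t\le\epsilon^2$. From now on the run notation refers to this stage.

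For one seed, make up to $S^{35}$ runs. The first starts at 0. Each later run starts where the previous one stopped and keeps its subspace. A run succeeds if it does not abort and its last Jacobian $J$ has $\tau_{1/P}(J^T)\le m/50$. Let $u_\omega$ be the endpoint of the first successful run. The runs use $o(m)$ dimensions in total.

The following statements hold outside negligible events.

*All Jacobians are flat.* Up to $O(h)$ rows and columns, each is the completion of $J_E$ plus an independent matrix Brownian motion. The Brownian motion is evaluated at one of at most $e^{S^{36}}$ deterministic times. Apply Lemma 3 and a union bound.

*The first run has $\Phi_0\le s_0^2$.* After rescaling, the last test of the first stage gives $v\in E$ with $\|v\|^2\le k_*$ and $\|b+J^-v\|\le Ck_*^{3/2}$. Projecting $v$ onto $X$ preserves these bounds. Write
$$b=(b+J^-v)-J_Ev+J^+v.$$
With $R=R_{\lambda_0}(J_0)$, the first two terms contribute $O(\sqrt{k_*})$ to $\sqrt{\Phi_0}=\|R^{1/2}\pi_{\mathcal M}b\|$. Deleting the column in direction $v$ increases $R$ and makes it independent of $J^+v$. So the third term also contributes $O(\sqrt{k_*})$. Thus $\Phi_0\le Ck_*\le s_0^2$.

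*Later runs have $\Phi_0\le s_0^2$.* While $\rho_t>\rho_0/10$, flatness implies regularity, and abort is negligible by Lemma 4. Suppose a run stops at a later time $t$. Its residual is $r_{t-1}+e_{t-1}$. By (G1), the next run has
$$\Phi_0\le4s_{t-1}^2+Cs_{t-1}^4/\lambda_0\le s_0^2.$$

By Lemmas 4 and 11 and by (3), each run fails with conditional probability at most $e^{-c\beta m}$, apart from these negligible events. For $\lambda<1$ we use $m/4\le\tau_\lambda\le\tau_1$. So all runs fail with probability at most $e^{-2\mathcal E}$.

Now apply Proposition 6 in setting (II) to
$$\mathsf J_\omega=\pi_{\mathcal M\oplus\mathcal H}J_{u_\omega}|_{X_0\oplus E}.$$
This matrix is square, because $J_W$ is injective on $W_{\rm old}$ by (16). The hidden rows are $\mathcal H$ and the last columns are $X'$. Thus
$$\mathsf a_\omega=\pi_{\mathcal H}J^-u_\omega,\qquad\xi(u)=\pi_{\mathcal H}\big(J^+u+\tfrac12H(u,u)\big),\qquad\Xi(u)=\pi_{\mathcal M\oplus\mathcal H}\big(J^++H(u,\cdot)\big)|_{X'}.$$
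These fields are independent of everything that determines $u_\omega$, $\mathsf A_\omega$ and the means.

We check (H3) and (H4) for a fixed seed, writing $u=u_\omega$. We have $k_*/2\le\|u\|\le k_*^2$. The bounds on $\mathsf a_\omega$ and $\bar{\mathsf C}$ follow from the choice of $\mathcal H$ and $X'$. Flatness bounds $\tau_1(\mathsf A_\omega)$, and success gives $\dim N_\omega\le0.6m$.

Under $\mathbb G$, given the runs, the matrix $\pi_{Z^\perp}H(u,\cdot)|_{X_0}$ has independent $N(0,\|u\|^2)$ entries. Since $\pi_{\mathcal H}J_W=0$, this gives $\|\bar{\mathsf B}_\omega\|\le P$. By flatness there is a subspace $U'\subset\mathcal M\cap Z^\perp$ of dimension $ch^3$ with $\|\pi_{U'}J_u|_X\|\le h^3$. The Gaussian matrix $\pi_{U'}J_u|_{X_0}$ has least singular value at least 1. So every unit vector $z+v\in N_\omega$ has $\|z\|\le1/P+h^3\|v\|$, which gives (H4). By Lemma 9(c), these two estimates fail with negligible probability under the true law.

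Call a seed *good* if a run succeeds, no run aborts while $\rho_t>\rho_0/10$, and (H3) and (H4) hold. By Markov's inequality, with probability at least $1-e^{-\mathcal E}$ at least half of the seeds are good. Let $\mu$ be the seed law conditioned on being good.

For a good seed, each run adds at least $0.9\rho_0$ to $\|u\|^2$ and at most $C\beta\rho_0$ to $\sum\|v_t\|^2$. Lemma 5 applies to all runs together with $\sigma^2\le h$. So for $\dim V\le h$,
$$\mu\big(\|\pi_V\hat u\|^2>C\beta+Ch^2/k_*^2\big)\le e^{-h}.$$
This gives (H1) and (H2).

The algorithm draws $e^{2\mathcal L}$ seeds. Except with probability $CSe^{-\mathcal E}$, one of them is good and satisfies (8). Fix its endpoint $u$.

### 6.5 Return to the original system

In both stages, the final residual has the form $r+e$ from Lemma 4, with $e$ independent of $A_*$. Since $\|A_*\|_F\le\ell$, we have
$$\|b\|_-\le\ell k_*^{3/2},\qquad\|\pi_{\mathcal M}F^\circ(u)\|_-\le P\epsilon$$
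outside a negligible event. Negligible events remain negligible after a union bound over the $e^{2\mathcal L}$ seeds.

Choose $z_0\in W_{\rm old}$ with $F^\circ(u)+J_Wz_0\in\mathcal M\oplus\mathcal H$, and put $y_0=z_0+u$. By (8),
$$\|b+J_*y_0+\tfrac12H(u,u)\|_-\le2\epsilon^{0.9}.$$
Insert this and (15) into (18). Since $\ell\|u\|\Lambda^{-1/2}=o(1)$, we get $\|y_0\|_+\le\ell\sqrt\Lambda\|u\|$. Then (15) gives, for all $y$,
$$\|H(u,y)\|_-\le\Lambda^{-1/3}\|y\|_+.\tag{20}$$
In particular, (18) also holds with $J_u$ in place of $J_*$.

We now bound $J_u^{-1}$. Let $r\in\mathbb R^n$. The right singular space of $J_E$ above $\Lambda$ is mapped onto $U^\perp$, and on it $\|v\|_+\le2\|J_Ev\|_-$. By (20) and a Neumann series, there is a $v$ in this space with
$$\|v\|_+\le C\|r\|_-,\qquad r':=r-J_uv\in U,\qquad\|r'\|\le C\sqrt\Lambda\|r\|_-.$$
Solve $J_uy=r'$ by first finding $y^\flat$ from $\mathsf J_\omega$, and then the component in $W_{\rm old}$. By (8), $\|y^\flat\|\le\epsilon^{-0.3}\|r'\|$. By (18) for $J_u$,
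$$\|J_u^{-1}r\|_+\le P\epsilon^{-0.3}\|r\|_-.$$

It remains to compare $F(y_0)$ with $F^\circ(u)+J_Wz_0$, and $\nabla F(y_0)$ with $J_u$. There are three kinds of error, measured in the norms $\|\cdot\|_\pm$.

* Quadratic terms with an argument in $W_{\rm old}$ are at most $P^C\epsilon^2$, by (14) and (17).
* The value and Jacobian of $F_{\ge3}$ at $u$ involve only terms of degree at least 2 in $E$. They are centered Gaussian, independent of everything used so far, with covariance at most $(P/n)I$. They contribute at most $P^Cn^{-1/2}\le\epsilon^2$.
* By (G4) with $t=n$, we have $\|\nabla^3F\|\le\ell$ on the ball of radius $P$. So moving from $u$ to $y_0$ changes $F_{\ge3}$ and its Jacobian by at most $P^C\|z_0\|\le P^{C'}\epsilon^2$.

Thus, in these norms, $F(y_0)$ has size at most $3\epsilon^{0.9}$ and $\nabla F(y_0)^{-1}$ has norm at most $2P\epsilon^{-0.3}$. By (15) and the bound on $\nabla^3F$, the second derivative has norm at most $P^C$ within distance 1 of $y_0$.

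By Kantorovich's theorem, Newton's method for $F$ converges quadratically from $y_0$. At the limit, the inverse Jacobian has Euclidean norm $n^{O(1)}$. After $C\log N$ iterations the corresponding unit vector passes (1). The algorithm performs these iterations for every seed. This proves Proposition 8. ∎

## 7. Proof of Theorem 1

**Lemma 12.** *There is an always correct algorithm whose running time on a Kostlan system has second moment at most $(nD)^{Cn}$.*

*Proof.* By [Re], one can decide in $(nD)^{O(n)}$ operations whether $f$ has a zero on the sphere inside a given cube. If there is no zero, report this. Otherwise, repeatedly halve a cube containing a zero until its normalized center passes (1).

Let $\sigma$ be the minimum of $\sigma_{\min}(\nabla f(x)|_{x^\perp})$ over the real zeros $x$. The number of halvings is $O(\log(nD(1+\|f\|)(1+1/\sigma)))$. Let $G$ be a standard Gaussian $n\times n$ matrix. The Kac–Rice formula, Cauchy–Schwarz and (G3) give
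$$\mathbb P(\sigma\le t)\le2\sqrt{d_1\cdots d_n}\;\frac{\mathbb E\big[|\det G|\,\mathbf 1_{\sigma_{\min}(G)\le t}\big]}{\mathbb E|\det G|}\le(nD)^{Cn}\sqrt t.$$
Integrating this tail bound proves the lemma. ∎

If $n$ is bounded or $D>n^2$, then $(nD)^n\le N^{O(1)}$, and Lemma 12 suffices.

Otherwise, run the following algorithms in order, and stop as soon as a point passes (1).

1. If $D\le\log^{110}n$, run the algorithms of Proposition 8, doubling $m$ through its range.
2. Run the algorithms of Proposition 7, doubling $m$ through its range.
3. Run the algorithm of Lemma 12.

The answer is always correct. We bound the expected cost.

The first algorithm that is run costs $N^{O(1)}$. Indeed, in list 1 its cost is $N^C\exp(O((\log\log n)^{102}))$. If $D>\log^{110}n$, its cost is $N^C\exp(O(\log^{102}n))$, while $N\ge2^{\min(n,D)}$.

Every later algorithm is run only if its predecessor failed. Within either list, its contribution to the expected cost is at most
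$$N^Ce^{4Sm}e^{-S^{22}m/2}\le N^C,$$
where $m$ is the predecessor's parameter. There are $O(\log n)$ such terms.

The last algorithm of list 1 fails with probability at most $\exp(-\log^{110}n)$. This pays for the first algorithm of list 2. The last algorithm of list 2 fails with probability at most $\exp(-cn\log^2n)$. By Cauchy–Schwarz and $D\le n^2$, step 3 contributes at most
$$(nD)^{Cn}\exp(-cn\log^2n/2)=o(1).$$
The expected total cost is therefore $N^{O(1)}$. ∎
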